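\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Gh}{\hat{G}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\St}{\mathrm{St}}
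\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Bun}{Bun}

\title{Zeros of the zeta function and the failure of semisimplicity in the cuspidal cohomology of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove V.~Lafforgue's conjectural Arthur--Kottwitz decomposition of the cuspidal cohomology of stacks of shtukas. In sufficiently large characteristic, it fails for every non-trivial split semisimple group, every curve of positive genus and every level. The extra classes come from zeros of the zeta function and distinguished nilpotent orbits, and we compute them exactly for simple zeros. We also disprove the conjectures of Lafforgue and Zhu that only irreducible parameters occur for $\GL_r$ and that the Hecke action is semisimple.
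\end{abstract}

\tableofcontents

\section{Introduction and overview}

Let $X$ be a smooth projective geometrically connected curve over a finite field $\F_q$ of characteristic $p$, with function field $F$. Let $G$ be a split reductive group, and let $\Gh$ be its dual group over $k=\bar{\mathbb{Q}}_l$, where $l\neq p$. Fix a level, that is, a finite subscheme $D\subset X$.

A finite set $I$ and a representation $W$ of $\Gh^I$ determine a stack of shtukas over $(X\setminus D)^I$. We write $H_{I,W}$ for the compactly supported intersection cohomology of its geometric generic fibre in the middle degree. (If $G$ is not semisimple, one first divides by a lattice $\Xi$ in the centre.) The cuspidal part $H^{\cusp}_{I,W}$ is finite-dimensional and coincides with the Hecke-finite part \cite{Xue18a,Xue20}. It carries commuting actions of $\Gal(\bar F/F)^I$ and of the Hecke algebra $\T_D$, and when $W$ is trivial it is the space of cusp forms. The excursion operators of \cite{Laf18a} split it into generalised eigenspaces
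\[H^{\cusp}_{I,W}=\bigoplus_{\sigma}(H^{\cusp}_{I,W})_{\sigma},\]
indexed by semisimple parameters $\sigma:\Gal(\bar F/F)\rightarrow \Gh(k)$. Write $W_{\sigma}$ for $W$ with the action of $\Gal(\bar F/F)^I$ given by $\sigma$ in each factor. The expected structure of these spaces is the following.

\begin{conjecture}[V.~Lafforgue; Lafforgue--Zhu]\label{conj}\leavevmode
\begin{enumerate}
\item There are a finite set $\Sigma$ of semisimple parameters and representations $A_\sigma$ of their centralisers $C_\sigma\subseteq\Gh$ such that, for all $I$ and $W$, there is a Galois-equivariant isomorphism
\[H^{\cusp}_{I,W}\cong\bigoplus_{\sigma\in\Sigma}(A_\sigma\otimes W_\sigma)^{C_\sigma}.\]
\item If $G=\GL_r$, every $\sigma$ which occurs in some $H^{\cusp}_{I,W}$ is irreducible.
\item The $\T_D$-module $H^{\cusp}_{I,W}$ is semisimple.
\end{enumerate}
\end{conjecture}

Part 1 is conjecture (1.13) of \cite{Laf14}, which reappears as the heuristic (8.3) of \cite{Laf18b}. It is modelled on the multiplicity formulas of Arthur and Kottwitz. Parts 2 and 3 are stated in Remarque 2.3 and Section 3 of \cite{LZ18}.

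Lafforgue and Zhu proved part 1 above elliptic parameters \cite[Proposition 1.2]{LZ18}. They left open the other parameters, as well as the question of whether the excursion operators on $H^{\cusp}_{I,W}$ generate a reduced algebra. More recently, the trace theorem of \cite{AGK21} and the geometric Langlands equivalence of \cite{GR25} have given access to the unramified theory. Gaitsgory, Lafforgue and Raskin \cite{GLR26} used them to show that unramified cusp forms have elliptic Arthur parameters, as predicted. We use the same two theorems to show that all three parts of Conjecture \ref{conj} fail when $W$ is allowed to be non-trivial.

Throughout the paper, $X$ has genus $g\geq 1$, and $G$ is semisimple and non-trivial unless we say otherwise. We assume that $p$ satisfies the conditions of \cite[Sections 14.4.1 and D.1.1]{AGK20} for $G$, under which \cite{GR25} is proved. They hold once $p$ is large in terms of $G$. For statements about $\GL_r$ we impose them on $\PGL_r$. By a \emph{Frobenius eigenvalue} we mean a reciprocal root $\alpha\in k$ of the numerator of the zeta function of $X$.

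In Section 2, we describe the moduli space of geometrically unipotent Weil local systems by explicit equations, and relate its ring of functions to $H_{I,W}$. Each Frobenius eigenvalue $\alpha$ gives a subscheme
\[\{(\Phi,N)\in\Gh\times\gf : \Ad(\Phi)N=\alpha N\},\qquad \gf=\mathrm{Lie}(\Gh).\]
This is the moduli space of unipotent Weil--Deligne representations studied in \cite{Bel16,Fun23}, with $\alpha$ in place of $q$. Funck showed that its components attached to distinguished nilpotent orbits are vector bundles over single conjugacy classes of $\Phi$ \cite[Section 3.2]{Fun23}. Hecke eigenvalues are constant on such a component, so functions supported on it give cuspidal classes. The monodromy $N$ need not vanish on these classes.

In Section 3, we carry this out. For a distinguished nilpotent $e\in\gf$ with associated cocharacter $\lambda$, fix $\sqrt{\alpha}$ and set
\[\sigma_{\alpha,e}(\gamma)=\lambda(\sqrt{\alpha})^{\deg\gamma}.\]
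This parameter takes values in a torus. Corollaries \ref{cor-A} and \ref{cor-B} give the following.

\begin{theorem}\label{thm-main}
Let $\alpha$ be any Frobenius eigenvalue, let $e$ be regular nilpotent, and let $D$ be any level.
\begin{enumerate}
\item There is a representation $V$ of $\Gh$ such that $(H^{\cusp}_{\{1\},V})_{\sigma_{\alpha,e}}$ is not semisimple, even under the geometric Galois group. Hence Conjecture \ref{conj}(1) is false for $(G,X,D)$.
\item For every $r\geq2$, a sum of $r$ characters occurs as a parameter in the cuspidal cohomology of Drinfeld's shtukas of rank $r$. Hence Conjecture \ref{conj}(2) is false for $(\GL_r,X,D)$.
\end{enumerate}
\end{theorem}

When $\alpha$ is a simple root and $D=\emptyset$, Theorem \ref{thm-exact} determines $(H^{\cusp}_{I,W})_{\sigma_{\alpha,e}}$ with its Galois action, for all $I$, $W$ and all distinguished $e$.

In Section 4, we find a non-reduced point of the moduli space near which the Hecke eigenvalues are set-theoretically constant. This has the following consequence.

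\begin{theorem}[Theorem \ref{thm-hecke}]
Let $G=\SO_{12}$. There are curves $X$ over $\F_q$ and representations $V$ of $\Gh$ such that, at every level $D$, the $\T_D$-module $H^{\cusp}_{\{1\},V}$ is not semisimple and the algebra of excursion operators on it is not reduced.
\end{theorem}

We do not treat curves of genus zero, and none of our counterexamples concerns cusp forms themselves.

\section{Unipotent local systems and the relation to the cohomology of shtukas}

Let $\bar X=X_{\bar{\F}_q}$, and let $\Gamma=\pi_1(\bar X)\rtimes\Fr^{\mathbb{Z}}$ be the Weil group of $X$, where $\Fr$ lifts the arithmetic Frobenius and has degree $1$. Let $\Pi$ be the Tannakian group of lisse $k$-sheaves on $\bar X$. Let $Z$ be the functor which sends a $k$-algebra $A$ to the set of pairs $(r,\Phi)$, where $r:\Pi_A\rightarrow\Gh_A$ is a homomorphism, $\Phi\in\Gh(A)$, and
\[\Phi\, r(\gamma)\,\Phi^{-1}=r(\Fr\,\gamma\,\Fr^{-1}).\]
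Such a pair defines a homomorphism $\rho:\Gamma\rightarrow\Gh(A)$. By \cite[Theorem 24.1.4]{AGK20}, $Z=\Spec R$ is an affine scheme of finite type. The quotient $[Z/\Gh]$ is the classical truncation of the stack of arithmetic local systems, and the maximal ideals of $R^{\Gh}$ correspond to conjugacy classes of semisimple $\rho$.

Put $E=H^1(\bar X,k)^{\vee}$, the Tate module of the Jacobian with coefficients in $k$. The element $\Fr$ acts semisimply on $E$, with eigenspaces $E_\alpha$ indexed by the Frobenius eigenvalues. We fix an isomorphism $k\cong\mathbb{C}$, so that $|\alpha|=q^{1/2}$. The cup product gives a non-degenerate bivector $\omega=\sum_{i=1}^g a_i\wedge b_i\in\bigwedge^2E$ with $\Fr\,\omega=q\omega$.

\begin{definition}
Let $S$ be the affine scheme whose $A$-points are the pairs $(\Phi,N)$, with $\Phi\in\Gh(A)$ and $N:E\rightarrow\gf\otimes A$ a $k$-linear map, such that
\[\Ad(\Phi)N(h)=N(\Fr\, h)\ \text{ for all }h\in E,\qquad \sum_i[N(a_i),N(b_i)]=0.\]
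\end{definition}

\begin{prop}\label{prop-S}
The scheme $S$ is $\Gh$-equivariantly isomorphic to an open and closed subscheme of $Z$, whose $k$-points are those with $r$ unipotent. For every representation $V$ of $\Gh$ and $\gamma\in\Gamma$, the identity $\tr_V\rho(\gamma)=\tr_V(\Phi^{\deg\gamma})$ holds in $\Oc(S)$.
\end{prop}

\begin{proof}
The maximal pro-unipotent quotient $\Pi^{u}$ of $\Pi$ is the Malcev completion over $k$ of a surface group. By \cite{Lab70}, the graded Lie algebra $\bigoplus_{j\geq1}\mathfrak{l}_j$ of its lower central series is the free Lie algebra on $E$ modulo $\sum_i[a_i,b_i]$. The eigenvalues of $\Fr$ on $\mathfrak{l}_j$ have absolute value $q^{j/2}$. The filtration therefore has a unique $\Fr$-stable splitting, and $\mathrm{Lie}(\Pi^u)=\prod_j\mathfrak{l}_j$ (compare \cite{Pri09}). Thus a point of $S(A)$ consists of $\Phi$ and a homomorphism of Lie algebras $\bigoplus_j\mathfrak{l}_j\rightarrow\gf\otimes A$ which intertwines $\Fr$ and $\Ad(\Phi)$.

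Suppose that $A$ is Noetherian. For eigenvectors $h_1,\dots,h_j\in E$, the product $P=N(h_1)\cdots N(h_j)\in\End(V)\otimes A$ satisfies
\begin{equation}\label{eq-P}
\Phi P\Phi^{-1}=cP,\qquad c\in k,\quad |c|=q^{j/2}.
\end{equation}
The eigenspaces for distinct $c\in k$ are $A$-submodules whose sum is direct, so only finitely many are non-zero. Hence $P=0$ for large $j$. Taking $V$ faithful, we see that $N$ exponentiates to a homomorphism $\Pi^u_A\rightarrow\Gh_A$. This defines a morphism $S\rightarrow Z$.

Now let $A$ be a finite local $k$-algebra, and let $(r,\Phi)\in Z(A)$ be such that the reduction of $r$ is unipotent. Then $V\otimes A$ is a finite-dimensional unipotent representation of $\Pi$. So $r$ factors through $\Pi^u$, and $(r,\Phi)$ comes from a unique point of $S(A)$. The morphism $S\rightarrow Z$ is thus \'etale and injective on $k$-points, and so is an open immersion. Its image is closed because unipotence is a closed condition.

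Finally, \eqref{eq-P} gives $\tr(P\Phi^n)=c\tr(P\Phi^n)$, so this trace vanishes when $j\geq1$. For $\gamma\in\pi_1(\bar X)$, the operator $r(\gamma)-1$ is a linear combination of such products. This proves the trace identity.
\end{proof}

\begin{definition}
A point $\rho=(\Phi,N)\in S(k)$ is \emph{quasi-smooth} if $q^{-1}$ is not an eigenvalue of $\Ad(\Phi)$ on the centraliser of $N(E)$ in $\gf$.
\end{definition}

The dual of $H^2(\bar X,\gf_\rho)$ is $H^0(\bar X,\gf_\rho)(1)$, so this says that $H^2(\bar X,\gf_\rho)$ has no Frobenius coinvariants.

\subsection{From functions to cuspidal classes}

From now on, the notation $H_{I,W}$ refers to $D=\emptyset$ unless a level is mentioned. Following a construction of Drinfeld explained in \cite{LZ18}, set
\[M=\bigoplus_V H_{\{1\},V}\otimes V^{\vee},\]
where $V$ runs over the irreducible representations of $\Gh$. The next theorem is the form in which we use the geometric Langlands correspondence. It is a formal consequence of \cite{AGK20,AGK21,GR25}. Part 2 is a local form of the trace calculation in \cite{BLR24} and \cite[Section 1.5]{GR25}; we give the deduction because we need it before taking $\Gh$-invariants.

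\begin{theorem}\label{thm-input}\leavevmode
\begin{enumerate}
\item The space $M$ is a $\Gh$-equivariant $R$-module, and $H_{I,W}=(M\otimes W)^{\Gh}$. The group $\Gamma^I$ acts through the universal homomorphism $\Gamma^I\rightarrow\Gh(R)^I$, and the excursion operators act through $R^{\Gh}$. The Hecke operator $T_{V,v}$ at a place $v$ is multiplication by $\tr_V\rho(\mathrm{Frob}_v)$.
\item Let $M_S$ be the direct summand of $M$ supported on $S$. There is a $\Gh$-equivariant $\Oc(S)$-linear map $\Oc(S)\rightarrow M_S$ which is an isomorphism on the stalk at every quasi-smooth point.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Yc$ be the stack of $\Gh$-local systems on $\bar X$ with restricted variation. Its derived fixed locus $\Yc^{\Fr}$ has classical truncation $[Z/\Gh]$. Let $\mathcal{C}$ be the category of sheaves on $\Bun_G$ with nilpotent singular support. We quote three results.
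\begin{enumerate}
\item[(a)] The Hecke action makes $\mathcal{C}$ a module over $\QCoh(\Yc)$, and the categorical trace of Frobenius on $\mathcal{C}$ is thereby enhanced to an object $\Dc\in\QCoh(\Yc^{\Fr})$ \cite[Theorem 14.3.2 and Section 24]{AGK20}.
\item[(b)] The compactly supported cohomology of shtukas is the trace of Frobenius composed with the Hecke functor of $W$. That is, it equals $R\Gamma(\Yc^{\Fr},\Dc\otimes W)$, compatibly with monodromy along $\bar X^I$, fusion and partial Frobenius \cite[Section 4]{AGK21}.
\item[(c)] There is a $\QCoh(\Yc)$-linear, Frobenius-equivariant equivalence $\mathcal{C}\cong\IndCoh_{\Nilp}(\Yc')$, where $\Yc'$ is a union of connected components of $\Yc$ \cite[Section 1]{GR25}.
\end{enumerate}
Pull $\Dc$ back to the framed version of $\Yc^{\Fr}$, which is affine. Since $\Gh$ is reductive, (b) identifies $M$ with $H^0(\Dc)$ and gives part 1. For the last sentence of part 1 we use that Hecke operators are excursion operators \cite{Laf18a,Xue18b}.

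Let $\Yc^u$ be the component of the trivial local system. It lies in $\Yc'$, since the constant sheaf on $\Bun_G$ is a non-zero object of $\mathcal{C}$ supported over it. The objects of $\IndCoh_{\Nilp}(\Yc^u)$ with zero singular support form a copy of $\QCoh(\Yc^u)$, whose enhanced trace is the structure sheaf. The inclusion of this subcategory preserves compact objects, so it induces a map $\Oc\rightarrow\Dc$ over $(\Yc^u)^{\Fr}$. We show that its cone vanishes at quasi-smooth points; part 2 then follows by taking $H^0$.

Let $Y$ be the framed version of $\Yc^u$, a quasi-smooth formal affine scheme. Let $\phi$ be the automorphism $(r,\Phi)\mapsto(\Ad(\Phi)\circ r\circ\Fr^{-1},\Phi)$ of $Y\times\Gh$. Its classical fixed locus is $S$, and there $\Dc$ is the $\Oc(\Gh)$-linear trace of $\phi$ on $\IndCoh_{\Nilp}(Y)\otimes\QCoh(\Gh)$. Choose generators $\xi_1,\dots,\xi_m$ of the coherent module $H^1(T_Y)$, whose fibre at $r$ is $H^2(\bar X,\gf_r)$. Each $\xi_i$ defines a natural transformation $\id\rightarrow\id[2]$, and the projector onto objects with zero singular support is the \v{C}ech complex
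\[Q=\Big[\id\rightarrow\bigoplus_i\id[\xi_i^{-1}]\rightarrow\bigoplus_{i<j}\id[(\xi_i\xi_j)^{-1}]\rightarrow\cdots\Big];\]
see \cite[Sections 3 and 4]{AG15} and \cite[Section 21.1]{AGK20}. The trace of $\phi$ on the subcategory is $\Tr(\phi\circ Q)$, and $\Tr(\phi\circ-)$ preserves colimits. Our cone is therefore a finite extension of shifts of the localisations $\Dc[(\xi_{i_1}\cdots\xi_{i_j})^{-1}]$ with $j\geq1$.

By cyclicity of the trace, $\xi$ and $\phi(\xi)$ induce the same operator on $H^*(\Dc)$. So the action of $H^1(T_Y)|_S$ factors through its $\phi$-coinvariants. These form a coherent sheaf with fibre $H^2(\bar X,\gf_\rho)_{\Fr}$ at $\rho$, which vanishes near a quasi-smooth point by Nakayama's lemma. Near such a point every $\xi_i$ acts by zero on $H^*(\Dc)$, and the localisations vanish.
\end{proof}

For a semisimple element $s\in\Gh(k)$, let $\sigma_s$ be the parameter $\gamma\mapsto s^{\deg\gamma}$, and let $\mf_s\subset\Oc(\Gh)^{\Gh}$ be the maximal ideal of its conjugacy class. We regard $\Oc(S)$ as an $\Oc(\Gh)^{\Gh}$-algebra through $\Phi$, and define the ideal
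\[J_s=\Oc(S)[\mf_s^\infty]=\{f\in\Oc(S):\mf_s^nf=0\text{ for some }n\}.\]

\begin{corollary}\label{cor-classes}
Theorem \ref{thm-input} gives a map
\[c:(J_s\otimes W)^{\Gh}\longrightarrow(H^{\cusp}_{I,W})_{\sigma_s}\]
which commutes with $\Gamma^I$ and the Hecke operators. Moreover:
\begin{enumerate}
\item If $f$ has non-zero germ at a quasi-smooth point, then $c(f)\neq0$.
\item If $q$ is not an eigenvalue of $\Ad(s)$, then $c$ is an isomorphism.
\item For every level $D$, the target of $c$ embeds in the corresponding space of level $D$, compatibly with the Galois action and the Hecke operators away from $D$.
\end{enumerate}
\end{corollary}

\begin{proof}
A $k$-point of $Z$ has semisimplification $\sigma_s$ exactly when it lies in $S$ and the semisimple part of $\Phi$ is conjugate to $s$. The generalised $\sigma_s$-eigenspace of $H_{I,W}$ is thus $(M_S[\mf_s^\infty]\otimes W)^{\Gh}$. Adding level structure gives a finite \'etale cover of the generic fibre, so this space embeds equivariantly in the cohomology of level $D$.

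Let $y$ lie in its image, and let $\T_v$ be the spherical Hecke algebra at a place $v\notin D$. By the trace identity in Proposition \ref{prop-S}, $y$ is killed by an ideal $\mathfrak{a}\subset\T_v$ of finite codimension. The cohomology of level $D$ is finitely generated over $\T_v$ \cite{Xue18b}, so the subspace killed by $\mathfrak{a}$ is finite-dimensional. It is stable under $\T_D$, as $\T_v$ is central. Hence $y$ is cuspidal, by \cite{Xue18a,Xue20}. This defines $c$ and proves part 3.

Part 1 follows from Theorem \ref{thm-input}(2). In part 2, $q^{-1}$ is not an eigenvalue of $\Ad(s)$ either. All points of $S$ above a neighbourhood of $s$ in $\Gh\git\Gh$ are then quasi-smooth. So $\Oc(S)\rightarrow M_S$ is an isomorphism after localising at $\mf_s$, and hence on $\mf_s$-power torsion.
\end{proof}

\subsection{A lemma in invariant theory}

We will compute $J_s$ on a slice. Suppose that the centraliser $L$ of $s$ in $\Gh$ is connected, and let $\nf\subset\Oc(L)^L$ be the maximal ideal of $s$. For an affine open neighbourhood $\Omega$ of $s$ in $L\git L$, let $L_\Omega$ be its preimage in $L$, and put $S_\Omega=S\times_{\Gh}L_\Omega$.

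\begin{lemma}\label{lem-slice}
For all sufficiently small $\Omega$, restriction is a $\Gamma^I$-equivariant isomorphism
\[(J_s\otimes W)^{\Gh}\cong(\Oc(S_\Omega)[\nf^\infty]\otimes W)^L.\]
\end{lemma}

\begin{proof}
By Luna's slice theorem \cite{Lun73}, we may assume that $\Omega\rightarrow\Gh\git\Gh$ is \'etale, that $s$ is the only point of $\Omega$ above $\mf_s$, and that $\Gh\times^LL_\Omega\cong\Gh\times_{\Gh\git\Gh}\Omega$. Pulling back to $S$ gives
\[\Oc(S)\otimes_{\Oc(\Gh)^{\Gh}}\Oc(\Omega)\cong\mathrm{Ind}_L^{\Gh}\,\Oc(S_\Omega).\]
The map $\Oc(\Gh)^{\Gh}\rightarrow\Oc(\Omega)$ is flat and is an isomorphism modulo each power of $\mf_s$, so this base change does not alter $\mf_s$-power torsion. Also $\mf_s\Oc(\Omega)=\nf\Oc(\Omega)$. The lemma now follows from Frobenius reciprocity.
\end{proof}

\section{Results for distinguished nilpotent orbits}

In this section we prove Theorem \ref{thm-main}, and then refine it to an exact formula for simple zeros.

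\subsection{The slice at a zero of the zeta function}

Fix a Frobenius eigenvalue $\alpha$. Choose $h_0\in E_\alpha$ and a linear form $t:E\rightarrow k$ with $t\circ\Fr=\alpha t$ and $t(h_0)=1$. We also view $t$ as a non-zero homomorphism $\pi_1(\bar X)\rightarrow k$.

Let $e\in\gf$ be a distinguished nilpotent element, and let $\lambda$ be the cocharacter of an $\mathfrak{sl}_2$-triple containing $e$. It defines a grading $\gf=\bigoplus_i\gf(i)$ with $e\in\gf(2)$. Since $e$ is distinguished and $\Gh$ is semisimple, only even $i$ occur and
\begin{equation}\label{eq-dist}
\dim\gf(0)=\dim\gf(2);
\end{equation}
see \cite[Section 5.7]{Car85}. Put $s=\lambda(\sqrt\alpha)$, so that $\sigma_s=\sigma_{\alpha,e}$. As $\alpha$ is not a root of unity, the centraliser $L$ of $s$ is the Levi subgroup centralising $\lambda$, with Lie algebra $\gf(0)$. Each $x\in\gf(2)$ gives a point $\rho_x=(s,\,h\mapsto t(h)x)$ of $S$. Explicitly,
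\[\rho_x(\gamma\,\Fr^n)=\exp(t(\gamma)x)\,s^n\qquad(\gamma\in\pi_1(\bar X)).\]

The element $s$ acts on $\gf(2j)$ by $\alpha^j$, which has absolute value $q^{1/2}$ only if $j=1$. We may therefore shrink $\Omega$ so that, for $\Phi\in L_\Omega$ and every Frobenius eigenvalue $\alpha'$, the operator $\Ad(\Phi)-\alpha'$ is invertible on $\gf(2j)$ unless $(j,\alpha')=(1,\alpha)$. Then, for all points of $S_\Omega$ with values in a $k$-algebra $A$,
\begin{equation}\label{eq-shape}
N(E_{\alpha'})=0\ \text{ for }\alpha'\neq\alpha,\qquad N(E_\alpha)\subseteq\gf(2)\otimes A.
\end{equation}

\subsection{The non-semisimplicity result for the regular orbit}

Suppose that $e$ is regular. Then $L$ is a maximal torus, and $e=\sum_ie_i$, where the $e_i$ are root vectors for a set of simple roots $\beta_i$ and form a basis of $\gf(2)$. Restrict $W$ to the diagonal copy of $\Gh$, and let $W^+$ be the sum of its weight spaces for the weights
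\[\sum_i m_i\beta_i\qquad\text{with all }m_i\in\mathbb{Z}_{\geq1}.\]
Let $\Gamma^I$ act on $W$ through $\rho_e$ in each factor. This action preserves $W^+$.

\begin{theorem}\label{thm-regular}
The representation $W^+$ of $\Gamma^I$ is a subquotient of $(H^{\cusp}_{I,W})_{\sigma_{\alpha,e}}$, at every level.
\end{theorem}

\begin{proof}
On $S_\Omega$ we can write $N(h_0)=\sum_in_ie_i$ by \eqref{eq-shape}, and the functions $n_i$ satisfy
\[(\beta_i(\Phi)-\alpha)\,n_i=0.\]
The map $(\beta_i)_i:L\rightarrow\prod_i\Gm$ is an isogeny, and so is \'etale. After shrinking $\Omega$, the functions $\beta_i-\alpha$ thus generate $\nf\Oc(\Omega)$. It follows that $\nf$ kills $\prod_in_i$.

Let $w\in W^+$ have weight $\sum_im_i\beta_i$. The element
\[\Big(\prod_in_i^{m_i}\Big)\otimes w\ \in\ \Oc(S_\Omega)\otimes W\]
is $L$-invariant and killed by $\nf$, and its value at $\rho_e$ is $w$. By Lemma \ref{lem-slice}, the image of the $\Gamma^I$-equivariant evaluation map
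\[\mathrm{ev}_{\rho_e}:(J_s\otimes W)^{\Gh}\longrightarrow W\]
therefore contains $W^+$.

The centraliser of $e$ lies in $\bigoplus_{j\geq0}\gf(2j)$, where all eigenvalues of $\Ad(s)$ have absolute value at least $1$. So $\rho_e$ is quasi-smooth, and $\ker c\subseteq\ker\mathrm{ev}_{\rho_e}$ by Corollary \ref{cor-classes}(1). The image of $\mathrm{ev}_{\rho_e}$ is thus a quotient of the image of $c$. This proves the theorem for $D=\emptyset$, and Corollary \ref{cor-classes}(3) gives it for all $D$.
\end{proof}

\begin{corollary}\label{cor-A}
Let $V$ be the irreducible representation of $\Gh$ whose highest weight is twice the sum of the positive roots. At every level, the geometric Galois group acts non-semisimply on $(H^{\cusp}_{\{1\},V})_{\sigma_{\alpha,e}}$, and Conjecture \ref{conj}(1) is false.
\end{corollary}

\begin{proof}
The highest weight $\mu$ is regular dominant, and all its coefficients in the $\beta_i$ are at least $2$. So the weight space for $\mu-\beta_1$ is a line in $V^+$, which $e$ maps onto the highest weight line. Hence $\pi_1(\bar X)$ acts on $V^+$ unipotently and non-trivially. Subquotients of semisimple representations are semisimple, so Theorem \ref{thm-regular} gives the first claim.

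If $\sigma$ is semisimple, the Zariski closure of its image is reductive, so $V_\sigma$ is semisimple. The same is then true of the subrepresentation $(A_\sigma\otimes V_\sigma)^{C_\sigma}$ of $A_\sigma\otimes V_\sigma$. Conjecture \ref{conj}(1) would therefore make $H^{\cusp}_{\{1\},V}$ semisimple under the Galois group, and hence under the geometric Galois group, which is normal in it.
\end{proof}

\begin{corollary}\label{cor-B}
Take the group $\GL_r$ with $r\geq2$, and let $I=\{1,2\}$ and $W=\St\boxtimes\St^\vee$. At every level, the parameter
\[\bigoplus_{i=1}^r\big(\sqrt{\alpha}^{\,r+1-2i}\big)^{\deg}\]
occurs in $H^{\cusp}_{I,W}$. In particular, Conjecture \ref{conj}(2) is false.
\end{corollary}

\begin{proof}
First take $G=\PGL_r$. The highest root $\beta_1+\dots+\beta_{r-1}$ is a weight of $W$, so $W^+\neq0$, and $\sigma_{\alpha,e}$ occurs by Theorem \ref{thm-regular}.

The stack of $\GL_r$-shtukas for $W$, modulo $\Xi$, is a torsor over the stack of $\PGL_r$-shtukas under the finite Picard groupoid $\Bun_{\Gm}(\F_q)/\Xi$. (It is surjective by Lang's theorem for the Jacobian, since the modification has total degree zero.) Pullback thus identifies the cohomology for $\PGL_r$, Hecke-equivariantly, with the part of the cohomology for $\GL_r$ on which the centre acts trivially. We obtain a non-zero Hecke-finite class for $\GL_r$ whose eigenvalues are those of the displayed parameter. By the Chebotarev and Brauer--Nesbitt theorems, these eigenvalues determine the parameter.
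\end{proof}

\subsection{The exact formula at a simple zero}

Now let $e$ be any distinguished nilpotent element. By \eqref{eq-dist}, after choosing bases we can define a polynomial on $\gf(2)$ by
\[\Delta(x)=\det\big(\ad x:\gf(0)\rightarrow\gf(2)\big).\]

\begin{theorem}\label{thm-exact}
Suppose that $\dim E_\alpha=1$ and $D=\emptyset$. Then $(H^{\cusp}_{I,W})_{\sigma_{\alpha,e}}$ is isomorphic to the space of $L$-equivariant polynomial maps $f:\gf(2)\rightarrow W$ which are divisible by $\Delta$. The group $\Gamma^I$ acts by
\[\big((\gamma_i)_i\cdot f\big)(x)=(\rho_x(\gamma_i))_i\cdot f(x).\]
\end{theorem}

\begin{proof}
If $\alpha^2=q$, then $\omega$ would make $E_\alpha$ a symplectic space, which is impossible in dimension $1$. So $q$ is not an eigenvalue of $\Ad(s)$. By Corollary \ref{cor-classes}(2) and Lemma \ref{lem-slice}, it remains to compute $\Oc(S_\Omega)[\nf^\infty]$.

By \eqref{eq-shape}, the map $N$ is determined by $x=N(h_0)$, and the commutator equation holds automatically. Writing $\Phi=su$, we identify $S_\Omega$ with the part lying over $\Omega$ of the scheme
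\[B=\{(u,x)\in L\times\gf(2):\Ad(u)x=x\}.\]
The zero set of $\nf$ is the locus where $u$ is unipotent. Let $J=\Oc(B)[\nf^\infty]=\Oc(S_\Omega)[\nf^\infty]$, and let $C=\{1\}\times\gf(2)\subset B$, with ideal $I_C$. We will show that restriction to $C$ maps $J$ isomorphically onto $\Delta\cdot\Oc(C)$. This proves the theorem, because the point $(1,x)$ of $C$ is $\rho_x$.

The group $L$ has finitely many orbits on $\gf(2)$ \cite{Vin76}, and the preimage of each orbit in $B$ has dimension $\dim L$. As $B$ is defined by $\dim\gf(2)$ equations, it is a complete intersection. In particular, it has no embedded points. Each irreducible component is the closure of $L\cdot(K\times\{x\})$, where $x\in\gf(2)$ and $K$ is a connected component of the stabiliser $L_x$.

Suppose that $u$ is unipotent throughout such a component. Unipotent elements of $L_x$ lie in $L_x^\circ$, so $K=L_x^\circ$, and this group is unipotent. Complete $x$ to an $\mathfrak{sl}_2$-triple whose semisimple element $y$ lies in $\gf(0)$, taking $y=0$ if $x=0$. The element $d\lambda(1)-y\in\gf(0)$ is semisimple, because $d\lambda(1)$ is central in $\gf(0)$. It commutes with $x$, so it lies in the Lie algebra of $L_x^\circ$ and must be zero. The representation theory of $\mathfrak{sl}_2$ now shows that $\ad x:\gf(0)\rightarrow\gf(2)$ is surjective, and hence bijective by \eqref{eq-dist}. So $K=\{1\}$, the orbit of $x$ is open, and the component is $C$.

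Conversely, $C$ is a component by \eqref{eq-dist}. The Jacobian criterion shows that $B$ is smooth at $(1,e)$, so $B$ is reduced at the generic point of $C$.

An element of $J$ therefore has zero germ at the generic point of every component other than $C$, while an element of $I_C$ has zero germ at the generic point of $C$. Since there are no embedded points, $J\cap I_C=0$, and so $I_CJ=0$. As $\nf\Oc(B)\subseteq I_C$, it follows that $J$ is the annihilator of $I_C$, and that $J$ embeds in $\Oc(C)$.

Choose local coordinates $z_1,\dots,z_m$ on $L$ at $1$. Near $C$, the $m$ equations of $B$ have the form $\sum_ja_{ij}z_j$. Both these equations and the $z_j$ are regular sequences, so the annihilator of $I_C$ is generated there by $\det(a_{ij})$ \cite[Corollary 2.3.10]{BH93}. At $(1,x)$, the matrix $(a_{ij})$ is the derivative of $u\mapsto\Ad(u)x-x$, which is $-\ad x$. Its determinant is $\Delta(x)$ up to a non-zero constant, as required.
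\end{proof}

\begin{example}
Let $G=\PGL_2$, and let $X$ be an ordinary elliptic curve, so that both Frobenius eigenvalues are simple. Here $\gf(2)$ is a line and $\Delta$ is a coordinate on it. Thus $(H^{\cusp}_{I,W})_{\sigma_{\alpha,e}}=W^+$. For $W=\St\boxtimes\St$, each eigenvalue $\alpha$ contributes a line to the cuspidal $H^2_c$ of the moduli surface of shtukas. For $W=\mathrm{Sym}^4\St$ with one leg, it contributes a non-split extension of $\alpha^{\deg}$ by $\alpha^{2\deg}$.
\end{example}

\begin{remark}
In Theorem \ref{thm-exact}, a map $f$ which is homogeneous of degree $j$ takes values in the part of $W$ on which $s$ acts by $\alpha^j$. Since $j\geq\deg\Delta>0$, all these classes have weight strictly below the middle weight, and there are none when $W$ is trivial. So the parameters $\sigma_{\alpha,e}$ of that theorem carry no unramified cusp forms, in agreement with \cite{GLR26}.
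\end{remark}

\section{Hecke operators for orthogonal groups}

The Hecke operators act by scalars on the spaces of Theorem \ref{thm-exact}. To disprove Conjecture \ref{conj}(3), we use several Frobenius eigenvalues at once. Let $G=\SO_{12}$, so that $\Gh=\SO_{12}$ and $\gf=\bigwedge^2\St$. Let $\zeta$ be a primitive sixth root of unity, and assume:
\begin{itemize}
\item[$(*)$] There is $\theta\in k$ such that $\theta,\theta\zeta,\dots,\theta\zeta^5$ are all Frobenius eigenvalues of $X$.
\end{itemize}
Such curves exist over every $\F_q$. Indeed, the Frobenius eigenvalues of the Weil restriction of an elliptic curve from $\F_{q^6}$ to $\F_q$ are stable under multiplication by $\zeta$, and every abelian variety over $\F_q$ is a quotient of a Jacobian \cite{Gab01}.

\subsection{Construction of a parameter}

Fix $\tau$ with $\tau^2=\theta$, so that $|\tau|=q^{1/4}$. Write $\St=U\oplus U^\vee$ with both summands isotropic, and let $u_1,u_2,a,b,c,d$ be a basis of $U$. Define $\Phi_0\in\GL(U)\subset\Gh$ by
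\begin{gather*}
\Phi_0u_1=\tau u_1,\qquad \Phi_0u_2=\tau(u_1+u_2),\\
\Phi_0a=\tau\zeta^3a,\qquad\Phi_0b=\tau\zeta b,\qquad\Phi_0c=\tau\zeta^4c,\qquad\Phi_0d=\tau\zeta^2d.
\end{gather*}
The six vectors
\begin{gather*}
x_0=u_1\wedge u_2,\qquad x_1=c\wedge a,\qquad x_2=d\wedge u_1,\\
x_3=a\wedge u_1,\qquad x_4=a\wedge b,\qquad x_5=b\wedge c
\end{gather*}
lie in the abelian subalgebra $\bigwedge^2U\subset\gf$, and $\Ad(\Phi_0)x_j=\theta\zeta^jx_j$. For each $j$, choose $h_j\in E_{\theta\zeta^j}$ and a linear form $t_j$ on $E$ with $t_j\circ\Fr=\theta\zeta^jt_j$ and $t_j(h_j)=1$. Then
\[\rho_0=\Big(\Phi_0,\ h\mapsto\sum_jt_j(h)x_j\Big)\]
is a point of $S$. It is quasi-smooth, because the eigenvalues of $\Ad(\Phi_0)$ have absolute value $q^{-1/2}$, $1$ or $q^{1/2}$. Let $s$ be the semisimple part of $\Phi_0$.

\begin{lemma}\label{lem-rigid}
There is $f\in J_s$ with $f(\rho_0)\neq0$.
\end{lemma}

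\begin{proof}
Let $(\Phi,N)\in S(k[[z]])$ reduce to $\rho_0$. We first show that the characteristic polynomial of $\Phi$ on $\St$ is constant. By Hensel's lemma, the generalised eigenspaces of $\Phi_0$ lift to a $\Phi$-stable decomposition of $\St\otimes k[[z]]$. Let $U_0$ be the summand lifting $\langle u_1,u_2\rangle$. Let $U_a,U_b,U_c,U_d$ be the rank one summands lifting the lines through $a,b,c,d$, and let $\mu_a,\mu_b,\mu_c,\mu_d$ be the eigenvalues of $\Phi$ on them.

Project $N(h_0),\dots,N(h_5)$ respectively to the $\Phi$-stable summands
\[\textstyle\bigwedge^2U_0,\quad U_c\otimes U_a,\quad U_d\otimes U_0,\quad U_a\otimes U_0,\quad U_a\otimes U_b,\quad U_b\otimes U_c\]
of $\gf\otimes k[[z]]$. The $j$th projection reduces to $x_j$, so it is a non-zero eigenvector with the constant eigenvalue $\theta\zeta^j$.

The cases $j=1,4,5$ show that $\mu_c\mu_a$, $\mu_a\mu_b$ and $\mu_b\mu_c$ are constant. So $\mu_a^2$ is constant, and hence so are $\mu_a,\mu_b,\mu_c$. The case $j=3$ then shows that $\tau$ is an eigenvalue of $\Phi$ on $U_0$, and the case $j=0$ shows that the determinant on $U_0$ is $\tau^2$. Both eigenvalues on $U_0$ are therefore $\tau$. The case $j=2$ now gives $\mu_d=\tau\zeta^2$. As $\Phi$ is orthogonal, its other six eigenvalues are the inverses of these six.

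The characteristic polynomial determines a point of $\Gh\git\Gh$ up to finitely many choices. So the map $S\rightarrow\Gh\git\Gh$ is constant on every irreducible curve through $\rho_0$, and hence is set-theoretically constant on every irreducible component through $\rho_0$. Some power $\mf_s^n$ therefore maps to zero in the local ring $\Oc_{S,\rho_0}$. Since $\mf_s^n$ is finitely generated, it kills some $f\in\Oc(S)$ with $f(\rho_0)\neq0$.
\end{proof}

\begin{lemma}\label{lem-tangent}
For every integer $n\neq0$, the function $\tr_{\St}(\Phi^n)-\tr_{\St}(s^n)$ is non-zero in $\Oc_{S,\rho_0}$.
\end{lemma}

\begin{proof}
We work over $k[\epsilon]/(\epsilon^2)$. Let $\Phi_\epsilon\in\GL(U)$ agree with $\Phi_0$ on $u_1,u_2,a,b,c$, and set $\Phi_\epsilon d=\tau\zeta^2(1+\epsilon)d$. We have
\[\Phi_\epsilon(u_1-\epsilon u_2)=\tau(1-\epsilon)(u_1-\epsilon u_2).\]
So $x_2'=d\wedge(u_1-\epsilon u_2)$ is an eigenvector of $\Ad(\Phi_\epsilon)$ with eigenvalue exactly $\theta\zeta^2$. The other five $x_j$ do not involve $d$. Replacing $(\Phi_0,x_2)$ by $(\Phi_\epsilon,x_2')$ thus gives a tangent vector to $S$ at $\rho_0$. With $\delta=\tau\zeta^2$, our function takes the value $n(\delta^n-\delta^{-n})\epsilon$ on it. This is non-zero, since $|\delta|>1$.
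\end{proof}

\subsection{The non-reducedness result}

\begin{theorem}\label{thm-hecke}
Let $G=\SO_{12}$, and suppose that $X$ satisfies $(*)$. There is an irreducible representation $V$ of $\Gh$ such that, for every level $D$ and every place $v\notin D$, the Hecke operator $T_{\St,v}$ is not diagonalisable on $H^{\cusp}_{\{1\},V}$. Consequently, Conjecture \ref{conj}(3) is false, and the algebra generated by the excursion operators on $H^{\cusp}_{\{1\},V}$ is not reduced.
\end{theorem}

\begin{proof}
By Lemma \ref{lem-rigid}, some isotypic component of the $\Gh$-module $J_s$ does not vanish at $\rho_0$. So there are an irreducible $V$ and an element $f\in(J_s\otimes V)^{\Gh}$ with $f(\rho_0)\neq0$. Let $n$ be the degree of $\mathrm{Frob}_v$, and put $T=T_{\St,v}-\tr_{\St}(s^n)$. By Proposition \ref{prop-S} and Theorem \ref{thm-input}(1), $T$ acts on $f$ as multiplication by the function of Lemma \ref{lem-tangent}.

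This function lies in $\mf_s$, so a power of $T$ kills $c(f)$. On the other hand, one coordinate of $f$ is a unit in $\Oc_{S,\rho_0}$, so $Tf$ has non-zero germ at $\rho_0$ by Lemma \ref{lem-tangent}. Corollary \ref{cor-classes}(1) gives $Tc(f)\neq0$. Hence $T_{\St,v}$ is not diagonalisable for $D=\emptyset$, and by Corollary \ref{cor-classes}(3) the same holds at every level prime to $v$.

The operator $T_{\St,v}$ is central in $\T_D$, so it would be diagonalisable on a finite-dimensional semisimple $\T_D$-module. It is also an excursion operator, so it would be diagonalisable if the finite-dimensional commutative algebra of excursion operators were reduced. This proves the last two claims.
\end{proof}

\end{document}
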